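# Wall crossing for all Kleinian singularities of Einstein four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that Einstein metrics on the minimal resolution of a singularity $\mathbb C^2/\Gamma$, $\Gamma\subset SU(2)$, converge to an orbifold metric whose self-dual curvature has rank two at the singular point. We prove that $\Gamma$ is of type $A_1$, $A_2$, $A_3$ or $D_4$, and that all four types occur. In the Poincaré–Einstein setting we prove that every such degeneration takes place on the side $\det \mathbf R_+>0$ of Biquard's wall, and we compute the determinant to leading order. No assumption is made on the bubble tree.

## 1. Introduction

On an oriented four-orbifold with $\mathrm{Ric}=\Lambda g$, let $\mathbf R=\mathbf R_+=\frac{\mathrm{Scal}}{12}+W_+$ be the curvature operator on $\Lambda^+$. Its trace is $\Lambda$. We write $\Delta=\operatorname{tr}\nabla^2$.

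Let $(U,g_0)$ be a small closed ball around a singular point $p$ of an Einstein orbifold, with an oriented chart in $\mathbb C^2/\Gamma$, where $\{1\}\ne\Gamma\subset SU(2)$. Let $X_\Gamma$ be the preimage of the closed unit ball in the minimal resolution, regarded only as an oriented smooth manifold.

**Definition.** A *resolving sequence* is a sequence of Einstein metrics $g_j$ on $X_\Gamma$ with oriented embeddings $\iota_j:U\setminus B(p,s_j)\to X_\Gamma$, where $s_j\to0$ and $\iota_j(\partial U)=\partial X_\Gamma$, such that:

- $\iota_j^*g_j\to g_0$ smoothly away from $p$;
- the diameter of the complement of the image of $\iota_j$ tends to $0$.

A Poincaré–Einstein (PE) metric is an asymptotically hyperbolic metric with $\Lambda=-3$. It is *nondegenerate* if $P=\nabla^*\nabla-2\mathring R$ has no $L^2$ kernel. If $g_0$ is nondegenerate, each nearby conformal infinity $\gamma$ has a PE orbifold filling $g_0(\gamma)$, which tends to $g_0$ in the uniform $C^k$ norms as $\gamma\to\gamma_0$ [B0, L].

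### Previous results

- Biquard [B1] desingularized nondegenerate PE orbifolds at $A_1$ points where $\det\mathbf R=0$.
- The main theorem of [B2] says that, if $\mathbf R(p)$ has rank 2, these metrics lie on the side $\det\mathbf R(g_0(\gamma))(p)>0$. The same is shown for certain *partial* desingularizations of $D_k$ and $E_k$, which contain one exceptional curve and remain singular. For $A_k$ with $k\ge2$, the side is determined only under an additional condition on the 4-jet of $g_0$.
- In [B3], Biquard desingularized $A_2$ points of rank 2 satisfying that additional condition. In [B2, B3] he expects the iteration to extend to all $A_k,D_k,E_k$, subject to $k$ obstructions on the jets of $g_0$.
- For closed manifolds, Ozuch [O2] showed that $\det\mathbf R(p)=0$ is necessary for desingularization by trees of Kähler ALE spaces. In [O3] he obtained $\operatorname{rk}\mathbf R(p)\le1$ at $A_1$ points under global hypotheses: integrability, together with rigidity, stability or transversality. LeBrun and Ozuch [LO] treat conformally Kähler limits with $\Lambda>0$.

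### New results

Suppose $\mathbf R(p)$ has rank 2, and let $D\neq0$ be the product of its nonzero eigenvalues. Let $u$ be the eigenvalue function of $\mathbf R(g_0)$ that vanishes at $p$. The kernel of $\mathbf R(p)$ defines a complex structure $\pm J$ at $p$. The $J$-invariant part of $-D^{-1}\nabla^2u(p)$ has two double eigenvalues $w_1,w_2$, which we call the *weights*. By (2) below, $w_1+w_2=2$.

The *first bubble* is the nonflat blow-up limit at the largest scale (see §2).

**Theorem A.** *If $(U,g_0)$ has a resolving sequence, then $\operatorname{rk}\mathbf R(p)\le2$. If the rank is 2, then $\Gamma$ is of type $A_1$, $A_2$, $A_3$ or $D_4$, and the first bubble $Y$ is a partial or full resolution of $\mathbb C^2/\Gamma$. Moreover:*

- *For $A_3$ and $D_4$, $Y$ contains only the central curve of the Dynkin diagram, and $w_1=w_2=1$.*
- *For $A_2$, one has $\frac23\le w_i\le\frac43$. The areas of the two curves of $Y$ satisfy $\mathcal A_1:\mathcal A_2=(3w_1-2):(3w_2-2)$, where a contracted curve has area 0.*

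The theorem is local and holds for every $\Lambda$. So for $A_k$ ($k\ge4$), $D_k$ ($k\ge5$), $E_6$, $E_7$ and $E_8$, a resolving sequence forces $\mathbf R(p)$ to have the Kähler spectrum $(0,0,\Lambda)$. For these groups the rank-two iteration proposed in [B2, B3] can never be completed, whatever the higher jets of $g_0$.

**Theorem B.** *Let $(M_0,g_0)$ be a nondegenerate PE orbifold with boundary defining function $x$ and one singular point $p$, of any Kleinian type. Assume $\operatorname{rk}\mathbf R(p)=2$. Let $g_j$ be PE metrics on $(M_0\setminus U)\cup X_\Gamma$ with conformal infinities $\gamma_j\to\gamma_0$ in $C^\infty$. Assume that $g_j\to g_0$ in the following sense: the $g_j$ form a resolving sequence on $X_\Gamma$, and $g_j-g_0(\gamma_j)\to0$ in $x^\nu C^k(g_0)$ outside $U$, for some $\nu\in(0,3)$ and all $k$. Then*
$$\det\mathbf R(g_0(\gamma_j))(p)>0\quad\text{for all large }j.$$
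*More precisely, along any subsequence with first bubble $Y=\lim\varepsilon_j^{-2}g_j$,*
$$\varepsilon_j^{-2}\det\mathbf R(g_0(\gamma_j))(p)\to D^2\kappa,\qquad
\kappa=\begin{cases}\dfrac{|\Gamma|\,\mathcal A}{4\pi}&(A_1,A_3,D_4),\\[3mm]
\dfrac{4\mathcal A_1^2+7\mathcal A_1\mathcal A_2+4\mathcal A_2^2}{6\pi(\mathcal A_1+\mathcal A_2)}&(A_2),\end{cases}$$
*where $\mathcal A$ is the area of the unique curve of $Y$.*

This extends the theorem of [B2] from particular glued families to all smooth degenerations, for every $\Gamma$, with no condition on higher jets.

**Theorem C.** *Each of $A_1,A_2,A_3,D_4$ occurs with $\operatorname{rk}\mathbf R(p)=2$, for a resolving sequence of complete smooth PE metrics.*

The $A_1$ case of Theorem C is classical. We do not treat wall crossing in rank at most 1, and we do not decide whether the interior weights for $A_2$ are realized.

The proofs use the small eigenvalue of $\mathbf R(g_j)$ in place of an expansion of the metric. On each bubble it converges, up to a pluriharmonic term, to a moment map with mean zero on every exceptional curve. Few such moment maps exist. The link between the second-order curvature and a moment map was found in [B2] for bubbles with one curve.

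## 2. Tools

### Curvature identities

Let $(\omega_i)$ be an oriented orthogonal frame of $\Lambda^+$ with $|\omega_i|^2=2$. For an Einstein metric we have, with cyclic permutations,
$$\nabla\omega_1=a_3\otimes\omega_2-a_2\otimes\omega_3,\qquad da_1+a_2\wedge a_3=-\mathbf R\omega_1.\tag{1}$$
The Weitzenböck formula is
$$\Delta\mathbf R=2\Lambda\mathbf R-2\mathbf R^2-4\operatorname{adj}\mathbf R.\tag{2}$$
Put $T=\nabla\mathbf R$. Commuting $\nabla$ with $\Delta$ involves only $\mathrm{Ric}$ and the curvature of $\Lambda^+$, both linear in $\mathbf R$. Hence
$$\Delta T=\mathbf R*T,\tag{3}$$
where $*$ denotes a universal bilinear contraction. It is essential that $W_-$ does not occur in (2) or (3).

### Bubble trees

A resolving sequence is noncollapsed by Bishop–Gromov, and has bounded $L^2$ curvature by Gauss–Bonnet. We use the bubble-tree theorem [A, BKN, Ba], with the neck coordinates of [O1]. Its proof is local near the concentration point.

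After passing to a subsequence, there is a finite tree with root $(U,g_0)$, of scale 1. The other vertices, the *bubbles*, are nonflat Ricci-flat ALE orbifolds $Y$ with scales $\varepsilon_Y=\varepsilon_{Y,j}\to0$. The following hold.

1. $\varepsilon_Y^{-2}g_j$ converges smoothly on compact subsets of the regular part $Y^\circ$.
2. The children of a vertex correspond bijectively to its singular points $q$. The group at infinity of the child is the orbifold group $\Gamma_q$.
3. There are constants $K_0$ and $\delta\in(0,1)$ such that a parent of scale $\varepsilon$ and its child of scale $\varepsilon'\ll\varepsilon$ are joined by a neck $\{K_0\varepsilon'\le r\le\varepsilon/K_0\}\subset\mathbb R^4/\Gamma_q$, on which
$$r^k|\partial^k(g_j-e)|\le C_k\eta,\qquad \eta=(\varepsilon'/r)^\delta+(r/\varepsilon)^\delta.\tag{4}$$
After rescaling, these charts converge to a chart near $q$ in the parent, and to a chart at infinity in the child.
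4. The necks and fixed compact cores of the $Y^\circ$ cover $X_\Gamma$.

The first bubble is the child of the root. Let $\rho$ be a function on $(X_\Gamma,g_j)$ comparable to $\varepsilon_Y$ on each core and to $r$ on each neck.

### Hyperkähler ALE orbifolds

Every hyperkähler ALE orbifold is one of Kronheimer's spaces $Y_{(\zeta_1,\zeta_2,\zeta_3)}$, where $\zeta_i$ corresponds to the class $[\omega_i]$ ([K], and [Ba] for orbifolds). It is ALE of order 4, and it is flat only if all $[\omega_i]$ vanish.

If $[\omega_2]=[\omega_3]=0$, there is a $J_1$-holomorphic map $\pi:Y\to\mathbb C^2/\Gamma$, which is a chart of order 4 at infinity. The space $Y$ is obtained from the minimal resolution by contracting some exceptional curves. We call the remaining ones the *curves of $Y$*. The identity component of the centralizer of $\Gamma$ in $U(2)$ acts on the quotient construction, and so lifts to holomorphic isometries of $Y$ (compare [B2, §2]).

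**Lemma 1.** *Let $Y$ be a nonflat hyperkähler ALE orbifold.*

*(a) If a 1-form on $Y^\circ$ satisfies $\Delta\alpha=0$, is bounded near the singular points and is $O(r^{1-\delta})$ at infinity, then $\alpha=0$.*

*(b) If $\Delta v=4$ on $Y$ and $dv=O(r)$, then $v=Q-\kappa+o(1)$ and $\nabla^2v\to\partial^2Q$ at infinity, for an invariant quadratic form $Q$ and a constant $\kappa$. The form $Q$ determines $v$ up to a constant. The number $\kappa$ is the same in all ALE charts of order $\beta>2$.*

*Proof.* We use the usual expansion at infinity in Euclidean harmonic polynomials. The group at infinity fixes no nonzero covector. Thus in (a) the form decays. It extends across the singular points, and the maximum principle for $|\alpha|^2$ gives $\alpha=0$.

In (b) there is no linear term, for the same reason. Two solutions with the same $Q$ differ by a bounded harmonic function, hence by a constant. Finally, the transition map between two charts of order $\beta$ has second derivatives $O(r^{-1-\beta})$. By equivariance it is a linear isometry plus $O(r^{1-\beta})$. This changes $Q$ by a rotation and a term $O(r^{2-\beta})$. ∎

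## 3. A uniform estimate for $\nabla\mathbf R$

Fix a resolving sequence and a bubble tree.

**Lemma 2.** *$\mathbf R(g_j)$ is uniformly bounded, and all bubbles are hyperkähler.*

*Proof.* We argue as in [N]. On a compact Einstein domain, the Gauss–Bonnet and signature formulas give
$$2\chi+3\tau=\frac1{4\pi^2}\int\Big(2|W_+|^2+\frac{\mathrm{Scal}^2}{24}\Big)+b.$$
The boundary term $b$ consists of local integrals and the eta invariant. It is scale invariant and continuous under smooth convergence. Applying the formula to large domains in a smooth Kronheimer space shows that $b=(2\chi+3\tau)(X_\Gamma)$ for the round boundary in the flat cone.

Now apply it to the domain $X_j(s)$ bounded by $\iota_j(\partial B(p,s))$. We obtain
$$\lim_{s\to0}\limsup_{j}\int_{X_j(s)}|\mathbf R|^2=0.$$
By (2), $\Delta|\mathbf R|\ge-C|\mathbf R|^2$. The local Sobolev constants are uniform, so Moser iteration bounds $\mathbf R$.

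It follows that $\Lambda^+$ is flat on each bubble $Y$. Suppose the group at infinity of $Y$ lies in $SU(2)$. Then the holonomy of $\Lambda^+$ is trivial on the end, so the holonomy cover has one Euclidean end for each sheet. By the splitting theorem for orbifolds there is only one sheet. Thus $Y$ is hyperkähler, and its orbifold groups lie in $SU(2)$. Induction down the tree finishes the proof. ∎

Put $M_j=1+\sup|T|/\rho$. Lemma 2 and Schauder estimates for (2) and (3) give
$$|\nabla^kT|\le C_kM_j\rho^{1-k}.\tag{5}$$

**Lemma 3.** *On each neck there is a tensor $L_j$, with coefficients linear in the coordinates, such that $|\partial L_j|\le CM_j$ and*
$$|T-L_j|+r|\partial(T-L_j)|\le CM_j\,r\eta.\tag{6}$$

*Proof.* Lift to an annulus in $\mathbb R^4$. By (3), (4), (5) and $r^2\le\eta$, the components of $T$ satisfy $|\Delta_eT|\le CM_j\eta/r$.

Split $\Delta_eT$ into two terms, bounded by $CM_jr^{-1}(\varepsilon'/r)^\delta$ and $CM_jr^{-1}(r/\varepsilon)^\delta$, and extend them by zero. The exponents $1\pm\delta$ are not integers. We can therefore solve both Poisson equations on $\mathbb R^4\setminus\{0\}$, with solutions that satisfy the bound in (6).

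After subtracting these solutions, we have a harmonic tensor bounded by $CM_jr$. Expand it in homogeneous harmonic functions, and let $L_j$ be the part of degree 1. Away from the two extreme dyadic annuli, the part of degree $\ge2$ is $O(M_jr^2/\varepsilon)$ and the part of degree $\le0$ is $O(M_j\varepsilon')$, with the corresponding derivative bounds. Both are $O(M_jr\eta)$. On the extreme annuli $\eta$ is bounded below, and (6) follows from (5). ∎

**Proposition 4.** *The sequence $M_j$ is bounded. Thus $|\nabla\mathbf R|\le C\rho$.*

*Proof.* Suppose $M_j\to\infty$, and regard $T$ as a 1-form with values in $\operatorname{End}\Lambda^+$. On each vertex $Y$, the forms $T/(M_j\varepsilon_Y^2)$ subconverge to a limit $T_Y$. On the root this limit is zero. On a bubble, its components in a parallel frame are harmonic by (3), and they are bounded near the singular points.

Suppose the limit vanishes on a parent. Apply (6) at $r=s\varepsilon$, and let $j\to\infty$ and then $s\to0$. This gives $\partial L_j/M_j\to0$. By (6) again, the limit on the child is $O(r^{1-\delta})$, so it vanishes by Lemma 1(a).

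By induction all the limits vanish, and $\partial L_j/M_j\to0$ on every neck. On the part $K\varepsilon'\le r\le\varepsilon/K$ of a neck, (6) gives $|T|/(M_j\rho)\le o(1)+CK^{-\delta}$. On the rest of $X_\Gamma$ this ratio tends to zero. For large $K$ this contradicts the definition of $M_j$. ∎

## 4. The limiting problem on a bubble

Let $\lambda_1,\lambda_2,\lambda_3$ be the eigenvalues of $\mathbf R(g_0)(p)$, and let $Y$ be a bubble of scale $\varepsilon$. By Proposition 4, the unrescaled endomorphisms $\mathbf R(g_j)$ subconverge on $Y^\circ$ to a parallel endomorphism with these eigenvalues. Choose a parallel frame $(\omega_i)$ that diagonalizes it.

Take a compact core $Y_c\subset Y^\circ$. The links are rational homology spheres, so $H^1(Y_c;\mathbb R)=0$ and $H_2(Y_c;\mathbb R)=H_2(Y;\mathbb R)$. In frames $\hat\omega_i\to\omega_i$ for the metrics $\varepsilon^{-2}g_j$, equation (1) reads
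$$da_1+a_2\wedge a_3=-\varepsilon^2\,\mathbf R(g_j)\hat\omega_1,\quad\text{and cyclically.}\tag{7}$$
The connections converge to the trivial one. Put them in Coulomb gauge on $Y_c$, with vanishing normal component on the boundary. Since $H^1(Y_c;\mathbb R)=0$, we have
$$\|a\|_{C^{1,\alpha}}\le C\|da\|_{C^\alpha}\le C(\varepsilon^2+\|a\|_{C^\alpha}^2),$$
so $a=O(\varepsilon^2)$. Integrating (7) over cycles and dividing by $\varepsilon^2$ gives
$$\lambda_i[\omega_i]=0,\qquad i=1,2,3.$$
Since $Y$ is not flat, $\operatorname{rk}\mathbf R(p)\le2$.

**From now on the rank is 2**, with $\lambda_1=0$ and $D=\lambda_2\lambda_3$. Then $[\omega_2]=[\omega_3]=0$, so every bubble is a partial or full resolution for $J_1$.

After shrinking $U$, the operator $\mathbf R(g_j)$ has a simple small eigenvalue $u_j$ on all of $X_\Gamma$. It has a global eigenform $\omega$, since $X_\Gamma$ is simply connected. By the *weights* of a function, at a point or at infinity, we mean the eigenvalues of the $J_1$-invariant part of its Hessian. On the root we put $v=-u/D$.

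**Proposition 5.** *On each bubble $Y$, the functions $-u_j/(D\varepsilon_Y^2)$ subconverge to a smooth orbifold function $v$ such that:*

1. *$\Delta v=4$, and $dv=O(r)$ at infinity;*
2. *$\int_\Sigma v\,\omega_1=0$ for every curve $\Sigma$ of $Y$;*
3. *$v(q)=0$ at every singular point $q$;*
4. *the weights of $v$ at infinity equal the weights of the parent's function at the point where $Y$ is attached.*

*Proof.* Choose the frames $\hat\omega_i\to\omega_i$ again, now with $\hat\omega_1$ the eigenform. Differentiating the eigenvalue equation gives
$$T\hat\omega_1=du_j\otimes\hat\omega_1-(\mathbf R-u_j)(a_3\otimes\hat\omega_2-a_2\otimes\hat\omega_3).$$
By Proposition 4 and (5), $\varepsilon^{-2}du_j$, $\varepsilon^{-2}a_2$ and $\varepsilon^{-2}a_3$ subconverge smoothly on $Y^\circ$. Call the last two limits $\alpha_2,\alpha_3$. All three limits are constant multiples of components of $\lim\varepsilon^{-2}T$. They are therefore harmonic and locally bounded, and so extend smoothly to the orbifold.

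Since $a_1\to0$, equation (7) gives
$$d\alpha_2=-\lambda_2\omega_2,\qquad d\alpha_3=-\lambda_3\omega_3.\tag{8}$$
For every 2-cycle $c\subset Y_c$ it also gives
$$\int_c\big(\varepsilon^{-2}u_j\,\hat\omega_1+\varepsilon^{-4}a_2\wedge a_3\big)=0.\tag{9}$$
The oscillation of $\varepsilon^{-2}u_j$ on $Y_c$ is bounded, and $[\omega_1]\ne0$. So (9) bounds $\varepsilon^{-2}u_j$ itself, and the limit $v$ exists.

By (2), $\Delta u_j=2\Lambda_j u_j-2u_j^2-4D_j+O(|T|^2)$, where $D_j$ is the product of the other two eigenvalues. This proves 1.

By (9), the form $-Dv\,\omega_1+\alpha_2\wedge\alpha_3$ is closed and has zero periods on $Y$. A curve $\Sigma$ is a $J_1$-holomorphic sphere. By (8), $\alpha_2$ and $\alpha_3$ restrict to closed, hence exact, forms on $\Sigma$. The singular points cause no difficulty because the forms are bounded. Thus $\int_\Sigma\alpha_2\wedge\alpha_3=0$, which proves 2.

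On the neck at $q$ we have $|du_j|\le Cr$. At its inner end $u_j=O(\varepsilon'^2)$, by the bound just proved for the child. Hence $|u_j|\le Cr^2$ on the neck, which proves 3.

Finally, on any neck $|\partial\omega|\le C(r+\eta/r)\le C\eta/r$. Integrating from the sphere where $\eta$ is smallest shows that $\omega$ is a constant form plus $O(\eta)$. By (6),
$$\nabla^2u_j=\tfrac12\langle(\nabla T)\omega,\omega\rangle+O(|T|^2)$$
is also a constant plus $O(\eta)$. So the weights of $-u_j/D$ are constant along the neck up to $O(\eta)$. They do not change when the metric and the function are both divided by $\varepsilon^2$. Passing to the limit at the two ends of the neck proves 4. ∎

## 5. Proof of Theorem A

Let $Y$ be any bubble, with group $\Gamma'$ at infinity. Write $v=Q-\kappa+o(1)$ as in Lemma 1. In suitable unitary coordinates,
$$Q=\tfrac12\big(w_1|z_1|^2+w_2|z_2|^2\big)+\operatorname{Re}f,\qquad w_1+w_2=2,$$
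where $f$ is a holomorphic quadratic form. Both summands are $\Gamma'$-invariant. The function $f\circ\pi$ is holomorphic on $Y$ and vanishes on $E=\pi^{-1}(0)$. The set $E$ is connected and contains all the curves and singular points.

Set $\mu=v-\operatorname{Re}(f\circ\pi)$. The action $(e^{iw_1s}z_1,e^{iw_2s}z_2)$ lifts to holomorphic isometries of $Y$. The gradient of its moment map generates the lift of
$$(z_1,z_2)\mapsto(e^{w_1s}z_1,e^{w_2s}z_2).\tag{10}$$
This flow multiplies $\omega_2+i\omega_3$ by $e^{2s}$, so the moment map has Laplacian 4. By Lemma 1(b), it equals $\mu$ up to a constant.

Thus $J_1\nabla\mu$ is a holomorphic Killing field. By Proposition 5, $\mu$ has mean zero on each curve and vanishes at each singular point. Since $\operatorname{Re}(f\circ\pi)$ is pluriharmonic, $\mu$ and $v$ have the same weights everywhere.

Call a curve *fixed* if $\nabla\mu$ vanishes on it, and *moving* otherwise.

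**Lemma 6.** *One of the following holds.*

*(a) $Y$ has exactly one curve, which is fixed. The weights at each singular point are $\{0,2\}$.*

*(b) $Y$ is smooth and has exactly one curve, which is moving.*

*(c) $Y$ is smooth and has exactly two curves. They are moving and meet at a nondegenerate local minimum of $\mu$.*

*In cases (a) and (c), both weights at infinity are positive.*

*Proof.* A nonzero holomorphic vector field on $\mathbb P^1$ has at most two zeros. So on a moving curve, the only zeros of $\nabla\mu$ are the minimum and the maximum of $\mu$. The mean is zero, so $\mu<0$ at the first and $\mu>0$ at the second. At singular points and along fixed curves, both $\nabla\mu$ and $\mu$ vanish. Hence a moving curve contains no singular point and meets no fixed curve.

In an orbifold chart, the zero set of $\nabla\mu$ is a complex submanifold tangent to $\ker\nabla^2\mu$. Since $\Delta\mu=4$, it has complex dimension at most one. So two fixed curves cannot meet, and the weights along a fixed curve are $\{0,2\}$. As $E$ is connected, the existence of a fixed curve implies (a).

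Otherwise all curves are moving and $Y$ is smooth. An intersection point of two curves is a zero of $\nabla\mu$. By the sign of $\mu$ there, it is the minimum of both curves or the maximum of both. The curves are transverse and invariant, so the two weights at this point are nonzero and have the same sign. Their sum is 2, so the point is a minimum. Each curve has only one minimum, and no three curves share a point. Connectedness now gives (b) or (c).

In cases (a) and (c), the flow of $-\nabla\mu$ attracts a nonempty open set to $E$. Projecting to the linear flow (10) shows that $w_1,w_2>0$. ∎

Apply the lemma to the first bubble. In case (b), $\Gamma$ has type $A_1$. In case (c), it has type $A_2$.

In case (a), every child has weights $\{0,2\}$ at infinity, by Proposition 5(4). The last assertion of Lemma 6 forces the child to be in case (b). So all singular points of $Y$ have type $A_1$. In other words, removing one node from the Dynkin diagram of $\Gamma$ leaves no edge. The only possibilities are $A_1$, $A_2$, $A_3$ with its middle node, and $D_4$ with its central node.

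It remains to determine the weights. At the same time we compute the constant $\kappa$ in $v=Q-\kappa+o(1)$.

**Cyclic groups.** For $\Gamma=\mathbb Z_n$, the bubble is a Gibbons–Hawking space over $\mathbb R^3$, with potential $\sum_{i=1}^n\frac1{2|y-p_i|}$. Here $p_i=(c_i,0,0)$, $c_1\le\dots\le c_n$ and $\sum c_i=0$ (see [B2, Appendix]). The segment $[p_i,p_{i+1}]$, of length $l_i$, gives a curve of area $2\pi l_i$. Its area measure projects to $2\pi\,dy_1$.

Write $(w_1,w_2)=(1+b,1-b)$ and
$$\mu_0=\sum_i|y-p_i|+nb\,y_1.$$
Then $\Delta\mu_0=4$ and $\mu_0=\frac12(w_1|z_1|^2+w_2|z_2|^2)+o(1)$. So $\mu=\mu_0-\kappa$, and $\kappa$ is the mean of $\mu_0$ on any curve. On the $i$-th segment, $\mu_0$ is affine with slope $2i-n+nb$.

- For $n=2$, the mean is $\kappa=l_1=\mathcal A/2\pi$.
- For $n=4$, we have $l_1=l_3=0$ and the middle curve is fixed. Hence $b=0$ and $\kappa=2l_2=\mathcal A/\pi$.
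- For $n=3$, cases (a) and (c) both give $(1-3b)l_1=(1+3b)l_2$, that is, $3b=\frac{l_1-l_2}{l_1+l_2}$. This proves the stated range of the weights and the ratio of the areas. Since $c_2=(l_1-l_2)/3$,
$$\kappa=l_1+l_2+b(l_1-l_2)+\tfrac12(1+3b)l_2=\frac{4l_1^2+7l_1l_2+4l_2^2}{3(l_1+l_2)}.$$

**Type $D_4$.** Here $\Gamma$ acts irreducibly on $\mathbb C^2$, so $w_1=w_2=1$. The bubble is the quotient of an Eguchi–Hanson space by $\Gamma/\{\pm1\}$, a group of order 4. The case $n=2$ gives $\kappa=4\mathcal A/2\pi$.

This proves Theorem A. It also shows that $\kappa$ is the positive number stated in Theorem B. ∎

## 6. Proof of Theorem B

Every subsequence has a further subsequence with a bubble tree, so it suffices to prove the limit formula. Write $\varepsilon=\varepsilon_j$, $g=g_j$ and $\bar g=g_0(\gamma_j)$. Bars denote quantities computed from $\bar g$. We will compare the small eigenvalues of $g$ and $\bar g$ closely enough to detect the constant $\kappa$.

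Fix a normal orbifold chart for $g_0$ at $p$. Extend its radius $r$ to a positive function that is constant far from $p$. Take $x=1$ near $p$, and put $\Omega_\sigma=\{r\ge\sigma\}\subset M_0$. Let $\|h\|_{k,W}$ be the supremum of the scale-invariant $C^{k,\alpha}$ norms of $h$ on balls of radius comparable to $r$, divided by $Wx^\nu$. Fix a large $k$.

After applying diffeomorphisms supported near $p$ and tending to the identity, we may assume $\bar g(p)=g_0(p)$.

### Step 1. Harmonic gauge

The charts of the first neck converge to a chart near $p$ in which $g_0=e+O(r^\delta)$, with derivatives. By the transformation law for Christoffel symbols, this chart differs from a normal chart by $O(r^{1+\delta})$. Composing with this fixed change of chart preserves (4). So we may assume that the neck charts converge to our normal chart. We then join them to the maps $\iota_j$ on a fixed annulus.

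Now $g$ is a metric on $\Omega_\sigma$, where $\sigma=K\varepsilon$ and $K$ is large. The difference $g-\bar g$ is $O((\varepsilon/r)^\delta+r^\delta)$ near $p$, and tends to zero away from $p$. With $W=(\sigma/r)^{\delta/2}+r^{\delta/2}$, this gives
$$\limsup_j\|g-\bar g\|_{k+3,W}\le CK^{-\delta}.$$

We seek a vector field $V$ such that $\exp^{\bar g}V:(\Omega_\sigma,g)\to(M_0,\bar g)$ is harmonic. The model linear operator is $\Delta_{g_0}-3$. It is negative, and $\nu$ lies in its indicial interval at infinity. At $p$ it has no indicial root in $(-2,1)$, because $\Gamma$ fixes no vector. Consequently, on $M_0$:

- a source of size $r^{-1-\delta/2}$ has a solution of size $r^{1-\delta/2}$;
- a source of size $r^{-1+\delta/2}$ has a solution equal to a linear field plus $O(r^{1+\delta/2})$.

Extend a source on $\Omega_\sigma$ by a cutoff, and split it into these two types. This gives a right inverse, bounded from $\|\cdot\|_{k+1,W/r}$ to $\|\cdot\|_{k+3,r}$ uniformly in $\sigma$.

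The remaining terms of the harmonic map equation are of three kinds:

- terms containing $g-\bar g$ or its derivative, of size $O(K^{-\delta}W/r)$;
- the term $(\Delta_{\bar g}-\Delta_{g_0})V$, of size $o(1)\|V\|W/r$;
- terms at least quadratic in $V$ that contain the curvature of $\bar g$, of size $O(r\|V\|^2)$.

They satisfy the corresponding Lipschitz bounds, and $r\le CW/r$. For large $K$ and $j$, the contraction principle therefore gives a solution with $\|V\|_{k+3,r}\le CK^{-\delta}$.

Replace $g$ by its push-forward. On $\Omega_{2\sigma}$, the tensor $h=g-\bar g$ now satisfies $\|h\|_{k+2,1}\le CK^{-\delta}$ and
$$\bar Ph=h*\nabla^2h+\nabla h*\nabla h+h*h,\qquad\bar{\mathcal B}h=h*\nabla h.\tag{11}$$
Here $\mathcal B=-\operatorname{div}+\frac12d\operatorname{tr}$ is the Bianchi operator, and the contractions have bounded coefficients.

### Step 2. Decay faster than $r^{-2}$

Put $\beta=5/2$. We claim that the operators of $g_0$ satisfy, on $\Omega_{2\sigma}$ and uniformly for small $\sigma$,
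$$\|h\|_{k+2,r^{-\beta}}\le C\Big(\|Ph\|_{k,r^{-\beta-2}}+\|\mathcal Bh\|_{k+1,r^{-\beta-1}}+\big\|h|_{\{r\le8\sigma\}}\big\|_{k+2,r^{-\beta}}\Big)\tag{12}$$
for every symmetric tensor $h$ of finite norm.

Otherwise there are $\sigma_i\to0$ and tensors $h_i$ of norm 1 for which the bracket tends to zero. By nondegeneracy, $P:x^\nu C^{k+2,\alpha}\to x^\nu C^{k,\alpha}$ is an isomorphism on $M_0$ [B0, L]. Apply this to a cutoff of $h_i$, and use Schauder estimates near $p$. We find points $y_i$ in a fixed compact set at which $r^\beta|h_i|\ge c>0$. After passing to a subsequence, there are three cases.

*Case 1: $r(y_i)/\sigma_i$ is bounded.* Rescaling gives a nonzero Euclidean harmonic tensor on an exterior domain that vanishes on an annulus. This contradicts analyticity.

*Case 2: $r(y_i)\to0$ and $r(y_i)/\sigma_i\to\infty$.* Rescaling gives a nonzero harmonic tensor on $\mathbb R^4\setminus\{0\}$ bounded by $Cr^{-\beta}$. This is impossible because $\beta\notin\mathbb Z$.

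*Case 3: $r(y_i)$ is bounded below.* We obtain $h\ne0$ on $M_0\setminus\{p\}$ with $Ph=0$, $\mathcal Bh=0$ and $|h|\le Cr^{-\beta}x^\nu$. Since $\beta<3$, we have $h=Hr^{-2}+O(r^{-1})$ near $p$, with derivatives, for a constant tensor $H$. The leading term of $\mathcal Bh=0$ gives $H=\frac12(\operatorname{tr}H)e$, so $H=0$. The singularity is then removable, and this contradicts nondegeneracy.

This proves (12). Now fix $K$ so large that the quadratic terms of (11) can be absorbed in (12). The differences $\bar P-P$ and $\bar{\mathcal B}-\mathcal B$ are absorbed for large $j$. We conclude that
$$r^l|\nabla^lh|\le C\theta\quad(l\le k),\qquad\theta=(\varepsilon/r)^{5/2}.\tag{13}$$

### Step 3. Comparing the curvatures

Work on $\{2\sigma\le r\le r_0\}$. Regard $\mathbf R$ and $T$ as covariant tensors, and put
$$S=\mathbf R-\bar{\mathbf R},\qquad Z=T-\bar T,\qquad N=\sup\frac{|Z|}{r\theta}.$$
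Below, $C_0$ may depend on $r_0$, while $C$ does not. Neither depends on $j$.

At $r=r_0$, both $S$ and $Z$ are $O(\varepsilon^{5/2})$ by (13). At $r=2\sigma$, we have $|Z|\le C\varepsilon$, by Proposition 4 and because $\bar T(p)=0$ by $\Gamma$-invariance. So $|Z|\le C_0r\theta$ on both boundary components.

We have $|\bar\nabla S|\le|Z|+C\theta/r$. Integrating inwards from $r_0$ gives
$$|S|\le C_0\theta+CNr^2\theta.$$
Subtract the equations (3) for $g$ and $\bar g$. Using (5), Proposition 4 and (13), we get
$$|\bar\Delta Z|\le C\big(\theta/r+|Z|+r|S|\big)\le(C_0+CNr_0^2)\,\theta/r.$$
Since $\Delta_er^{-3/2}=-\frac34r^{-7/2}$, we have $\bar\Delta(r\theta)\le-\frac12\theta/r$ for small $r_0$. Kato's inequality and the maximum principle give $N\le C_0+CNr_0^2$. Fixing $r_0$ small, we obtain $N\le C_0$.

Now $du_j=\frac12\langle T\omega,\omega\rangle$, and the eigenform $\omega$ depends smoothly on $(g,\mathbf R)$. Hence
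$$|du_j-d\bar u|\le C\big(|Z|+r|S|+r\theta\big)\le C_0r\theta.$$
Integrating from $r_0$ once more gives
$$|u_j-\bar u|\le C_0\,\varepsilon^2(\varepsilon/r)^{1/2}.\tag{14}$$

### Step 4. Conclusion

Rescale the coordinates by $\varepsilon^{-1}$. By (13), they subconverge to an ALE chart $y$ of order $5/2$ on the first bubble. Since $d\bar u(p)=0$,
$$\varepsilon^{-2}\bar u(\varepsilon y)=\varepsilon^{-2}\bar u(p)+\tfrac12\nabla^2u(p)(y,y)+o(1)$$
locally uniformly in $y$. By (14) and Proposition 5, the numbers $\varepsilon^{-2}\bar u(p)$ are bounded, and each of their limit points $\ell$ satisfies
$$-Dv(y)=\ell+\tfrac12\nabla^2u(p)(y,y)+O(|y|^{-1/2}).$$
Lemma 1(b) gives $\ell=D\kappa$. Finally, $\det\bar{\mathbf R}(p)=(D+o(1))\,\bar u(p)$, and $\kappa>0$ was computed in §5. ∎

## 7. Proof of Theorem C

We use two published results.

**(i)** [B1, Theorem 0.1] Suppose that a nondegenerate PE orbifold has finitely many singular points, all of type $A_1$, with $\det\mathbf R=0$ at each. Then it is a limit of smooth PE metrics, obtained by gluing in an Eguchi–Hanson space at each of these points.

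**(ii)** [BR, §4] On trace-free tensors, viewed as sections of $\Lambda^-\otimes\Lambda^+$, an Einstein metric satisfies $\frac12P=d_-d_-^*-\mathbf R$, with $\mathbf R$ acting on the factor $\Lambda^+$.

On pure-trace tensors, $P=\nabla^*\nabla+6$. So by (ii), a PE orbifold is nondegenerate if $\mathbf R$ is negative definite on a dense set.

For each of the four groups we give a family of PE orbifolds $g_t$, for small $t\ge0$, with the following properties.

- For $t>0$, the space is a crepant partial or full resolution of $B^4/\Gamma$, with one curve $\Sigma$ and at most $A_1$ singularities.
- As $t\to0$, the curve shrinks to a point $p$, and $g_t$ converges to an orbifold metric $g_0$ on $B^4/\Gamma$.
- There is a function $s\in(0,1]$, equal to 1 exactly on $\Sigma$ (or at $p$ when $t=0$), such that
$$\operatorname{spec}\mathbf R=\big(-1+s^3,\ -1-\tfrac12s^3,\ -1-\tfrac12s^3\big).\tag{15}$$

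Given such a family, each $g_t$ with $t>0$ is nondegenerate and has $\det\mathbf R=0$ at its singular points. So (i) applies to it. A diagonal sequence is then a resolving sequence for $g_0$, and $\mathbf R(g_0)(p)$ has spectrum $(0,-\frac32,-\frac32)$.

### Types $A_1$, $A_3$, $D_4$

The AdS–Taub–bolt metrics on $T^*S^2$ [PP] can be written, for $0\le z<1$, as
$$g_t=\frac1{(1-z)^2}\Big[\frac GH\,dz^2+\frac{16H}{9G}\,\sigma_3^2+\frac{4G}{3(1-t)}(\sigma_1^2+\sigma_2^2)\Big],$$
$$G=(1+z)(z+t),\qquad 4H=z\big(6t+3(1+t)z+2z^2+(3-t)z^3\big).$$
Here the $\sigma_i$ are left-invariant forms on $SU(2)/\{\pm1\}$, with $\sigma_1^2+\sigma_2^2$ the metric of the unit sphere. These metrics satisfy (15) with $s=\frac{1-z}{1+z}$. They converge to the $\mathbb Z_2$ quotient of a Pedersen metric, as recalled in [B1]. This is the case $A_1$.

For $\Gamma=\mathbb Z_4$, or the quaternion group of order 8, take the quotient by $\Gamma/\{\pm1\}$. This group acts freely away from the zero section. The quotient has two, respectively three, singular points, all of type $A_1$. This gives $A_3$ and $D_4$.

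This family also checks Theorem B. The orbifold with the same conformal infinity as $g_t$ is a Pedersen quotient, and its small eigenvalue at $p$ is $6t/(1-t)$. This equals $D\cdot\mathrm{Area}(\Sigma)/2\pi$, since $D=9/4$ and $\mathrm{Area}(\Sigma)=16\pi t/(3(1-t))$.

### Type $A_2$

Put
$$G=(1+\xi z)(z+t\xi),\qquad 2F=t\xi^3-\xi^2+3\xi-b,\qquad 2H=z(3t+z+z^2+bz^3),$$
and
$$g_t=\frac1{(1-\xi z)^2}\Big[G\Big(\frac{d\xi^2}F+\frac{dz^2}H\Big)+\frac FG\big((t+z^2)d\varphi+z\,d\psi\big)^2+\frac HG\big((1+t\xi^2)d\varphi-\xi\,d\psi\big)^2\Big].$$
This is a Plebański–Demiański metric with $\Lambda=-3$. It is obtained from the form given in [AOS, §1.1] by the substitution
$$x=\frac{1-\sqrt t\,\xi}{1+\sqrt t\,\xi},\qquad y=\frac{z-\sqrt t}{z+\sqrt t},$$
together with a linear change of the angles. Put $s=\frac{1-\xi z}{1+\xi z}$. The metric $s^2g_t$ is Kähler, and we use its orientation. The curvature formula in [AOS] shows that $W_+$ has eigenvalues $\pm s^3(1,-\frac12,-\frac12)$, and that $W_-=0$ when $t=0$. Equation (2) selects the sign $+$. Thus (15) holds.

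For $(t,b)$ near $(0,2)$, the polynomial $F$ has simple roots $\xi_1$ near 1 and $\xi_2$ near 2. Take the domain $\xi_1\le\xi\le\xi_2$, $0\le z<1/\xi$. Its conformal boundary is $\xi z=1$.

For $t>0$, the Killing fields that vanish on the edges $z=0$ and $\xi=\xi_i$, normalized to rotate the normal planes at unit speed, are
$$K_0=\tfrac43\partial_\psi,\qquad K_i=\frac2{F'(\xi_i)}\big(\xi_i\partial_\varphi+(1+t\xi_i^2)\partial_\psi\big).$$
With $n_i=|F'(\xi_i)|/\xi_i$, direct substitution gives
$$(n_1+n_2)K_0=n_1K_1+n_2K_2.$$
At $t=0$ we have $n_1/n_2=\xi_2/\xi_1$. This ratio equals 2 at $b=2$, and its derivative in $b$ is nonzero. So we can choose $b=b(t)$ with $n_1=2n_2$. Then $3K_0=2K_1+K_2$.

Take the period lattice generated by $2\pi K_0$ and $2\pi K_1$. The metric closes up on the toric orbifold with fan $K_1,\ K_0,\ 3K_0-2K_1$. This is the crepant partial resolution of the $A_2$ singularity with one $A_1$ point.

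The region $\{z\le z_0\}$ has diameter $O(\sqrt{z_0+t})$. At $t=0$, the metric has bounded curvature, and as $z\to0$ it is asymptotic to the flat cone $\mathbb C^2/\mathbb Z_3$, with $r^2=8z$. By [BKN] it extends as an Einstein orbifold metric. The family therefore has all the required properties. ∎
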